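# Triangle finding in fewer than $n^{5/4}$ quantum queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $\tilde O(n^{5/4-1/380})$ quantum queries to the adjacency matrix suffice to decide whether an $n$-vertex graph contains a triangle. Thus Le Gall's exponent $5/4$, the best known since 2014, is not optimal. We also show that graph collision on any $n$-vertex graph can be solved with $\tilde O(n^{9/14})$ queries, improving the recent bound $\tilde O(n^{11/17})$. The main tool is a structural lemma. After conditioning on a few input bits, the strongly negatively correlated pairs of bits can be partitioned into a sparse remainder and small rectangles, which are cheap to search.

## 1. Introduction

**Triangle finding.** We have query access to the adjacency matrix of an $n$-vertex graph and must decide whether it contains a triangle. Grover search [1] gives $O(n^{3/2})$ queries. The subsequent bounds are:

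| Queries | Reference |
|---|---|
| $\tilde O(n^{13/10})$ | Magniez, Santha, Szegedy [2] |
| $O(n^{35/27})$ | Belovs [3] |
| $O(n^{9/7})$ | Lee, Magniez, Santha [4] |
| $\tilde O(n^{5/4})$ | Le Gall [5] |
| $O(n^{5/4})$ | Carette, Laurière, Magniez [6] |

Whether the exponent $5/4$ can be improved has remained open. It is still listed as the best known in November 2026 [7].

**Graph collision.** A graph $H$ on $n$ vertices is known, and we have query access to $x\in\{0,1\}^{V(H)}$. We must decide whether $x_u=x_v=1$ for some edge $uv$. The general bound $O(n^{2/3})$ is from [2], and bounds for special graphs appear in [8, 9]. A November 2026 preprint [10] proves the upper bound $\tilde O(n^{11/17})$ for all graphs and the lower bound $\Omega(\sqrt{n\log n})$ for some.

We improve both upper bounds.

**Theorem 1.** The bounded-error quantum query complexity of triangle finding is $\tilde O(n^{237/190})=\tilde O(n^{5/4-1/380})$.

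**Theorem 2.** For every $n$-vertex graph, the bounded-error quantum query complexity of graph collision is $\tilde O(n^{9/14})$.

Here $9/14<0.6429$, while $11/17>0.6470$. Both theorems concern queries only. The proofs use a minimax argument and give no bound on running time. We do not claim that either exponent is optimal.

### Method and credit

Our method loosely resembles the scheme of Caroppo, Da Lozzo and Di Battista [11]. They run Grover search around an oracle that looks for a conflicting pair, such as two retained edges that cross. They organise this oracle by partitioning the pair tests into groups that are cheap to run together. For a fixed drawing, this crossing test is graph collision on the crossing graph. Their groups are matchings, which save circuit depth. Our groups are rectangles chosen from the correlations of the input, which save queries.

The proof has four steps.

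1. By minimax, we may assume that negative inputs come from a known distribution.
2. We query a few bits, after which every bit that is reasonably likely to be 1 has small total correlation with the other such bits.
3. Bits that are all negatively correlated with one common bit must, on average, be positively correlated with each other. Step 2 limits the supply of positive correlation, so the negatively correlated pairs must cluster into small rectangles.
4. For triangles, we apply this decomposition twice, with two different amounts of stored data.

Section 2 repackages learning-graph techniques [3, 6], Ambainis's walk [12], and weighted decision trees [13, 14]. Section 3 contains variants of routines from [2, 8, 9]. Step 2 is a version of the pinning lemma [15, 16], and is related to Kleitman–Winston fingerprints [17]. Step 3 is inspired by the local-to-global correlation argument of Barak, Raghavendra and Steurer [18]. The sampling and the outer walk in Section 5 follow Le Gall [5]. The main new ingredients are Lemma 10 and the two-scale argument of Section 5.

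Apart from textbook facts, the only external result we use is Fact 3.

**Conventions.** Throughout, $n$ is large and inputs have $m\le n^2$ bits. We write $A\lesssim B$ for $A\le B(\log n)^{O(1)}$, with an absolute exponent. A *$\rho$-random subset* contains each element independently with probability $\rho$. Graphs are identified with their edge sets.

## 2. A calculus for squared query cost

Let $P,Z\subseteq\{0,1\}^m$ be disjoint sets of positive and negative inputs. A *representation* of a real matrix $K$ on $P\times Z$ consists of vectors $\alpha_{y,i},\beta_{x,i}$ such that, for all $y\in P$ and $x\in Z$,

$$\sum_{i:\,x_i\ne y_i}\langle\alpha_{y,i},\beta_{x,i}\rangle=K(y,x),\qquad \sum_i\|\alpha_{y,i}\|^2\le1 .$$

Its *cost* is the function $c(x)=\sum_i\|\beta_{x,i}\|^2$.

**Fact 3** (dual adversary bound [19, 20]). If the all-ones matrix on $f^{-1}(1)\times f^{-1}(0)$ has a representation with cost at most $B$ everywhere, then $f$ has bounded-error quantum query complexity $Q(f)=O(\sqrt B)$.

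Decision trees never repeat a query along a path. For a tree $\mathcal T$, let $d(x)$ be the number of queries made on $x$, and let $h(x)$ be the number answered 1. Put

$$\ell_{\mathcal T}(x)=d(x)\,(h(x)+1).$$

A set $I$ of coordinates is identified with the tree that reads it. Thus $\ell_I(x)=|I|(|x_I|+1)$, where $|x_I|$ is the Hamming weight.

**Lemma 4.**

(a) *Weighted Grover search.* Let finitely many matrices $K_\lambda$ have representations with costs $c_\lambda$. Suppose $0\le\omega_y(\lambda)\le\omega(\lambda)$ and $\sum_\lambda\omega_y(\lambda)\le1$ for all $y$. Then $\sum_\lambda\omega_y(\lambda)K_\lambda(y,x)$ has a representation with cost $\sum_\lambda\omega(\lambda)c_\lambda(x)$. Here $K_\lambda$ need only be defined on the rows $y$ with $\omega_y(\lambda)>0$.

(b) A sum of at most four represented matrices has a representation with four times the sum of their costs.

(c) Let $g$ be any function of the input. For each value $\xi$, suppose a matrix on the inputs with $g=\xi$ has a representation with cost $c_\xi$. Then the block-diagonal matrix with these blocks has a representation with cost $c_{g(x)}(x)$.

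(d) The matrix $\mathbf 1[x,y\text{ reach different leaves of }\mathcal T]$ has a representation with cost $\lesssim\ell_{\mathcal T}(x)$.

*Proof.* (a) Take direct sums over the $\lambda$ with $\omega(\lambda)>0$, scaling the $\alpha$-vectors by $\omega_y(\lambda)/\sqrt{\omega(\lambda)}$ and the $\beta$-vectors by $\sqrt{\omega(\lambda)}$. The norm condition holds because $\sum_\lambda\omega_y(\lambda)^2/\omega(\lambda)\le1$.

(b) Take direct sums, halving the $\alpha$-vectors and doubling the $\beta$-vectors.

(c) Use mutually orthogonal spaces for the blocks.

(d) Let $L=2(1+\ln m)$. Give each internal node $\tau$ two vectors $e_{\tau,0},e_{\tau,1}$, all of them orthonormal. Let $\sigma_{\tau,0}$ be one plus the number of queries before $\tau$. Let $\sigma_{\tau,1}$ be one plus the number of 1-answers before $\tau$. If $\tau$ queries $i$, then for inputs passing through $\tau$ set

$$\alpha_{y,i}=\frac{e_{\tau,y_i}}{\sqrt{L\sigma_{\tau,y_i}}},\qquad \beta_{x,i}=\sqrt{L\sigma_{\tau,1-x_i}}\;e_{\tau,1-x_i}.$$

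All other vectors are zero. The only nonzero inner product occurs at the node where $x$ and $y$ diverge, and it equals 1. The total squared norm for $y$ is at most two harmonic sums divided by $L$, hence at most 1. For $x$, each 0-answer costs at most $L(h(x)+1)$ and each 1-answer costs at most $Ld(x)$. The total is at most $2L\ell_{\mathcal T}(x)$. ∎

For a distribution $\mu$ whose support is disjoint from $P$, define

$$C(P,\mu)=\inf\ \mathbb E_{x\sim\mu}\,c(x),$$

where the infimum is over representations of the all-ones matrix on $P\times\operatorname{supp}\mu$. Only the negative inputs are averaged: the norm condition must hold for every positive input. Note that $C(\emptyset,\mu)=0$.

Identifying each leaf with the set of inputs that reach it, put

$$C(P,\mu\mid\mathcal T)=\sum_{\text{leaves }\xi:\ \mu(\xi)>0}\mu(\xi)\,C(P\cap\xi,\ \mu|\xi).$$

**Lemma 5.**

(a) If $P\subseteq\bigcup_jP_j$, then $C(P,\mu)\le\sum_jC(P_j,\mu)$.

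(b) If $\mu=\sum_j\lambda_j\mu_j$ is a mixture with positive weights, then $\sum_j\lambda_jC(P,\mu_j)\le C(P,\mu)$.

(c) $C(P,\mu)\lesssim\mathbb E_\mu\ell_{\mathcal T}+C(P,\mu\mid\mathcal T)$.

(d) If $B\ge1$ and $C(f^{-1}(1),\mu)\le B$ for every distribution $\mu$ on $f^{-1}(0)$, then $Q(f)=O(\sqrt B)$.

*Proof.* (a) Use Lemma 4(a) with $\omega\equiv1$, and with $\omega_y$ selecting one $P_j$ that contains $y$.

(b) Restrict a representation for $\mu$ to the support of each $\mu_j$.

(c) Write $1=\mathbf 1[\text{different leaves}]+\mathbf 1[\text{same leaf}]$ and use Lemma 4(b)–(d).

(d) Consider the cost functions of all representations of the all-ones matrix on $f^{-1}(1)\times f^{-1}(0)$. They form a nonempty convex set, by Lemma 4(d) and 4(a). Suppose this set misses the open convex set $\{c: c(x)<3B\text{ for all }x\}$. A separating hyperplane then gives a distribution under which every cost function has mean at least $3B$. Averaging it with the uniform distribution gives a fully supported $\mu$ with $C(f^{-1}(1),\mu)\ge3B/2$, a contradiction. Now apply Fact 3. ∎

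**Lemma 6** (walk). Let $V$ be a finite set, $j\in\{1,2\}$ and $0<\rho\le1$. A finitely supported random seed $\zeta$ specifies a coordinate set $I_0$, and coordinate sets $I_s$ of size at most $k$ for $s\in V$. For $A\subseteq V$ put $I(\zeta,A)=I_0\cup\bigcup_{s\in A}I_s$. Let $S\subseteq V$ be $\rho$-random and independent of $\zeta$.

Suppose each $y\in P$ has a $j$-element set $W_y\subseteq V$, and we are given sets $P_{\zeta,A}\subseteq P$ such that

$$\Pr_{\zeta,S}\,[\,y\in P_{\zeta,S\cup W_y}]\ge\tfrac12\qquad\text{for all }y\in P.$$

Then

$$C(P,\mu)\lesssim \mathbb E\,\ell_{I(\zeta,S)}(x)+\rho^{1-j}|V|k^2+\rho^{-j}\,\mathbb E\,C\big(P_{\zeta,S},\mu\mid I(\zeta,S)\big).$$

We call the three terms *setup*, *update* and *check*.

*Proof.* Write $W_y=\{s_1,\dots,s_j\}$ and $S_i=S\cup\{s_1,\dots,s_i\}$. Let $\chi_i$ indicate that $x$ and $y$ agree on $I(\zeta,S_i)$. Then

$$1=(1-\chi_0)+\sum_{i=1}^j(\chi_{i-1}-\chi_i)+\chi_j .$$

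For each $y$, average this identity over $(\zeta,S)$ conditioned on $y\in P_{\zeta,S_j}$. Let $\pi$ be the unconditioned law of $(\zeta,S)$. We have $\Pr[S_i=A]\le\rho^{-i}\Pr[S=A]$ for every $A$. So the conditioned law of $(\zeta,S_i)$ is pointwise at most $2\rho^{-i}\pi$.

Apply Lemma 4(a) to each averaged term, taking $\omega_y$ to be the conditioned law of the following label.

- For $1-\chi_0$, the label is $(\zeta,S_0)$ and $\omega=2\pi$. Lemma 4(d) gives the setup term.
- For $\chi_{i-1}-\chi_i$, the label is $(\zeta,S_{i-1},s_i)$ and $\omega(\zeta,A,s)=2\rho^{1-i}\pi(\zeta,A)$. For a fixed label, the matrix indicates agreement on $I(\zeta,A)$ and disagreement on $I_s$. It has cost $\lesssim k^2$ by Lemma 4(c),(d). Summing over labels gives at most the update term.
- For $\chi_j$, the label is $(\zeta,S_j)$ and $\omega=2\rho^{-j}\pi$. For a fixed label $(\zeta,A)$, only rows in $P_{\zeta,A}$ are used, and the matrix is block-diagonal with all-ones blocks. Lemma 4(c) gives the check term.

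Combine the terms using Lemma 4(b). ∎

## 3. Two ways to search among pairs

Sections 3 and 4 use the following setting. Each vertex $u$ has its own input bit $x_u$. Each pair $uv$ of distinct vertices has a bit $z_{uv}$, which is either another input bit or the constant 1. The pair is a *witness* if $x_u=x_v=z_{uv}=1$.

For a graph $H$, let $P(H)$ be the set of inputs with a witness in $H$. For $\mu$ supported outside $P(H)$, write

$$C(H,\mu)=C(P(H),\mu),\qquad p_u=\Pr_\mu[x_u=1],\qquad M(H,\mu)=\sum_{uv\in H}\Pr_\mu[x_u=x_v=1].$$

The quantity $M$ is linear in $\mu$ and additive over edge-disjoint graphs. By Lemma 5(a), $C$ is subadditive in $H$.

**Lemma 7** (nested search). Orient $H$ so that all tails lie in a set $T$. Then

$$C(H,\mu)\lesssim|T|+\sum_{(u\to v)\in H}p_u .$$

*Proof.* A single edge costs $\lesssim1$: read its bits and use Lemma 5(c). For the edges leaving $u$, first read $x_u$. If it is 0, no positive input remains. Otherwise sum over these edges. The cost is $\lesssim1+p_u\operatorname{outdeg}(u)$. Now sum over $u\in T$. ∎

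**Lemma 8** (rectangle search). Orient $H$ so that tails lie in $S$ and heads lie in $T$, where $S$ and $T$ may overlap. If $p>0$ and $p_u\le p$ for all $u\in S$, then

$$C(H,\mu)\lesssim|S|+|T|+p^{1/3}(|S||T|)^{2/3}+M(H,\mu).$$

*Proof.* Assume $H$ is nonempty. Apply Lemma 6 with $j=1$ and a $\rho$-random set $R\subseteq S$, reading $x_u$ for $u\in R$. Let $W_y$ consist of the tail of a witness. Let $P_R$ be the set of inputs having a witness with tail in $R$.

The setup term is at most $p\rho^2|S|^2+2|S|$, and the update term is $|S|$.

Given $x_R$, only edges $u\to v$ with $u\in R$ and $x_u=1$ matter. Reverse these edges and apply Lemma 7 to the conditional distribution. Averaging over $x_R$ and $R$ gives $\lesssim|T|+\rho M(H,\mu)$. Hence

$$C(H,\mu)\lesssim p\rho^2|S|^2+|S|+|T|/\rho+M(H,\mu).$$

Take $\rho=\min\{1,(|T|/(p|S|^2))^{1/3}\}$. If $\rho=1$, then $p|S|^2\le|T|$, so the claimed bound holds in that case too. ∎

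## 4. Conditioning and clustering

Fix a threshold $\theta\in[1/n,1]$. Call $u$ *heavy* if $p_u\ge\theta$, and *light* otherwise. For heavy $u,v$, possibly equal, put

$$\Gamma_{uv}=\frac{\Pr[x_u=x_v=1]}{p_up_v}-1=\langle g_u,g_v\rangle,\qquad g_u=\frac{x_u}{p_u}-1\in L^2(\mu).$$

Note that $\|g_u\|^2\le1/p_u$.

An edge between heavy vertices is *repulsive* if $\Gamma_{uv}\le-1/2$, and *residual* otherwise. Any graph $R$ of residual edges satisfies

$$\sum_{uv\in R}p_up_v\le2M(R,\mu).\tag{1}$$

Let $\psi(s)=\min\{s^2,|s|\}$.

**Lemma 9** (conditioning). Let $U$ be a set of vertices, $\mu$ a distribution and $r\ge1$. There is a decision tree $\mathcal T$ on the bits $(x_u)_{u\in U}$ with $\mathbb E_\mu\ell_{\mathcal T}\lesssim r^2/\theta$ and the following property. Every leaf has positive probability, and under its conditional distribution,

$$\sum_{v\in U\text{ heavy}}\psi(\Gamma_{uv})\le|U|/r\qquad\text{for every heavy }u\in U.\tag{2}$$

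*Proof.* At each node, compute all quantities under the current conditional distribution. If a heavy $u$ violates (2), query $x_u$. Otherwise stop. A violating vertex has $\theta\le p_u<1$, since $p_u=1$ gives $g_u=0$. Thus both answers have positive probability, and no query is repeated.

Consider the potential

$$\Phi=\sum_{v\in U}\ln(1+p_v/\theta)\in\big[0,\ |U|\ln(1+1/\theta)\big].$$

Suppose we query $u$, and let $p'_v$ be the new marginals. Put $s_v=(p'_v-p_v)/(p_v+\theta)>-1$. Since $\mathbb Es_v=0$, the expected decrease of $\Phi$ is

$$\sum_v\mathbb E\,[s_v-\ln(1+s_v)].$$

For all $s>-1$ we have $s-\ln(1+s)\ge\psi(s)/4$, as follows by integrating the derivative $s/(1+s)$ from 0. If the answer is 1 and $v$ was heavy, then $s_v=\Gamma_{uv}\,p_v/(p_v+\theta)$. The factor multiplying $\Gamma_{uv}$ is at least $1/2$, so $\psi(s_v)\ge\psi(\Gamma_{uv})/4$. The expected decrease is therefore at least $p_u|U|/(16r)$.

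It follows that, from any node, the expected number of further 1-answers is at most $K=16r\ln(1+1/\theta)$. Each query returns 1 with probability at least $\theta$, so the expected number of further queries is at most $K/\theta$.

For 0/1 variables $Y_i$ we have $(\sum_iY_i)^2=\sum_iY_i(1+2\sum_{i'>i}Y_{i'})$. Apply this to the indicators of 1-answers and to the indicators of queries, conditioning the $i$-th term on the first $i$ answers. This gives

$$\mathbb Eh^2\le K(1+2K),\qquad \mathbb Ed^2\le(K/\theta)(1+2K/\theta).$$

By Cauchy–Schwarz, $\mathbb E[d(h+1)]=O(K^2/\theta)$. ∎

If the sums in (2) are at most $D$, then each vertex has at most $4D$ repulsive neighbours. On $N$ vertices, Lemma 7 then gives cost $\lesssim ND$. The next lemma replaces $D$ by $\sqrt{D/\theta}$, at the price of an additive term $M$.

**Lemma 10** (clustering). Let $U$ be a set of at most $N$ heavy vertices. Suppose $D\ge1$ and $\sum_{v\in U}\psi(\Gamma_{uv})\le D$ for all $u\in U$. Then every graph $F$ of repulsive edges on $U$ satisfies

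$$C(F,\mu)\lesssim N\sqrt{D/\theta}+M(F,\mu).$$

*Proof.* Orient each edge away from an endpoint of smaller marginal, breaking ties arbitrarily. Group the edges by the interval $[p,2p)$ containing the tail's marginal, where $p=2^i\theta\le1$. There are $O(\log n)$ groups, so it suffices to treat one.

View this group as a bipartite graph on at most $2N$ vertices, with copies of the tails on the left and copies of the heads on the right. Every vertex has $\|g_u\|^2\le1/p$ and degree at most $4D$. Put $\kappa=\sqrt{D/p}\ge1$.

> **Claim.** Any subgraph with $e_0\ge2N\kappa/p$ edges contains $e\ge1$ edges between a left set $S$ and a right set $T$ such that
> $$|S|+|T|+p^{1/3}(|S||T|)^{2/3}\lesssim N\kappa\,e/e_0 .$$

*Finding the rectangle.* Let $\delta=e_0/(2N)\ge\kappa/p$. Repeatedly deleting vertices of degree below $\delta$ removes fewer than $e_0$ edges. This leaves a nonempty subgraph of minimum degree at least $\delta$. Work in this subgraph, and write $\mathcal N(\cdot)$ for its neighbourhoods. Since $\kappa/p\le\delta\le4D=4\kappa^2p$, we have

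$$1/p\le4p\kappa.\tag{3}$$

For a right vertex $v$, repulsion gives $\langle g_v,\sum_{u\in\mathcal N(v)}g_u\rangle\le-\deg(v)/2$. By Cauchy–Schwarz,

$$\sum_{u,u'\in\mathcal N(v)}\Gamma_{uu'}=\Big\|\sum_{u\in\mathcal N(v)}g_u\Big\|^2\ge\frac p4\deg(v)^2 .$$

Terms smaller than $p/8$ contribute at most $p\deg(v)^2/8$. The remaining terms therefore contribute at least $p\delta\deg(v)/8$. Summing over $v$ gives

$$\sum_u\ \sum_{u':\,\Gamma_{uu'}\ge p/8}\Gamma_{uu'}\,|\mathcal N(u)\cap\mathcal N(u')|\ \ge\ \frac{p\delta}8\sum_u\deg(u),$$

where $u,u'$ range over left vertices. Choose $u$ whose inner sum is at least $p\delta\deg(u)/8$, and set $T=\mathcal N(u)$.

The values $\Gamma_{uu'}$ in this inner sum lie in $[p/8,1/p]$. Split this range into $J=O(\log n)$ dyadic intervals. For some $\gamma\in[p/8,1/p]$, the set $S=\{u':\gamma\le\Gamma_{uu'}<2\gamma\}$ carries at least a $1/J$ fraction of the sum. Let $e$ be the number of edges between $S$ and $T$. Then

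$$e\ge\frac{p\delta|T|}{16J\gamma},\qquad |S|\le\frac D{\psi(\gamma)}=\frac{\kappa^2p}{\psi(\gamma)},\qquad p|T|\ge\kappa.\tag{4}$$

*Bounding its cost.* Put $Y=p\kappa|T|/\gamma$. The first inequality in (4) gives $Y\le32J\,N\kappa e/e_0$. It remains to show that each of the three terms in the claim is $O(Y)$.

- By (3), $\gamma\le4p\kappa$. Hence $|T|\le4Y$.
- Since $\psi(\gamma)\ge\gamma p/8$, we have $|S|\le8\kappa^2/\gamma\le8Y$.
- We have $p\gamma^3\le8\psi(\gamma)^2$: use $p\le8\gamma$ if $\gamma\le1$, and $p\gamma\le1$ otherwise. Hence
$$p|S|^2|T|^2\le\frac{\kappa^4p^3|T|^2}{\psi(\gamma)^2}\le\frac{8\kappa^4p^2|T|^2}{\gamma^3}\le\frac{8\kappa^3p^3|T|^3}{\gamma^3}=8Y^3 .$$

This proves the claim.

Apply the claim repeatedly, deleting the $e$ edges each time, until fewer than $2N\kappa/p$ edges remain. The ratios $e/e_0$ sum to at most a harmonic sum, which is $O(\log n)$. The deleted pieces are edge-disjoint, and their tails have marginals below $2p$. By Lemma 8, their total cost is $\lesssim N\kappa+M(F,\mu)$.

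By Lemma 7, the remaining edges cost $\lesssim N+2p\cdot2N\kappa/p\lesssim N\kappa$. Finally, $\kappa\le\sqrt{D/\theta}$. ∎

**Proposition 11.** Let $H$ have at most $N\le n$ vertices, and let $1/N\le\theta\le1$. Then

$$C(H,\mu)\lesssim N^{6/5}\theta^{-3/5}+\frac{M(H,\mu)}\theta+\min\{\theta|H|,\ \theta^{1/3}N^{4/3}\}.$$

*Proof.* Use Lemma 9 with $r=N^{3/5}\theta^{1/5}\in[1,N]$. The tree costs $\lesssim r^2/\theta=N^{6/5}\theta^{-3/5}$. At a leaf with conditional distribution $\nu$, split $H$ into three parts.

- *Edges with a light endpoint.* Orient them away from such an endpoint. They cost $\lesssim N+\theta|H|$ by Lemma 7, and $\lesssim N+\theta^{1/3}N^{4/3}+M(H,\nu)$ by Lemma 8.
- *Repulsive edges.* Lemma 10 with $D=N/r$ gives cost $\lesssim N^{6/5}\theta^{-3/5}+M(H,\nu)$.
- *Residual edges.* Both endpoints are heavy, so $p_u\le p_up_v/\theta$. Lemma 7 and (1) give cost $\lesssim N+M(H,\nu)/\theta$.

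Average over the leaves and apply Lemma 5(c). ∎

**Proof of Theorem 2.** Take $z\equiv1$. Every distribution on negative inputs has $M(H,\mu)=0$. Proposition 11 with $N=n$ and $\theta=n^{-1/7}$ gives

$$C(H,\mu)\lesssim n^{6/5+3/35}+n^{4/3-1/21}=2n^{9/7}.$$

Apply Lemma 5(d). ∎

## 5. Triangle finding

For triangles $M$ is not zero, and the factor $1/\theta$ in Proposition 11 cancels the gain from a direct application. We therefore classify vertices using one table of stored data. If an endpoint of the sought pair is light, a walk on that table is already cheap. Otherwise, either the pair is repulsive or it lies in a graph that is sparse by (1). We search this sparse graph using a second table, with more rows and fewer columns.

Let $V$ be the vertex set, and fix a distribution $\mu$ on triangle-free graphs. Let $P$ be the set of graphs containing a triangle. For each $G\in P$, fix a triangle $(u_G,v_G,w_G)$. Set $t=n^{1/190}$ and

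$$a_1=t^{141},\quad k_1=\lceil t^{96}\rceil,\quad a_2=t^{129},\quad k_2=\lceil t^{108}\rceil,\quad\theta=t^{-6},\quad r=t^{78},\quad\rho_i=a_i/n .$$

By Lemma 5(d), it suffices to prove $C(P,\mu)\lesssim t^{474}$.

The following values, up to constant factors, will be used below.

| Quantity | $i=1$ | $i=2$ |
|---|---|---|
| setup $(a_ik_i)^2$ | $t^{474}$ | $t^{474}$ |
| update $nk_i^2/\rho_i$ | $t^{431}$ | $t^{467}$ |
| $n/\rho_i^2$ | $t^{288}$ | $t^{312}$ |
| $n^3/k_i$ | $t^{474}$ | $t^{462}$ |

A $\rho_i$-random set $A\subseteq V$ satisfies $\mathbb E|A|^s=O(a_i^s)$ for $0\le s\le2$. Every use of Lemma 6 below has $j=2$ and $W_G=\{u_G,v_G\}$.

### 5.1 Removing pairs with many common neighbours

For $X\subseteq V$, let $\Delta_X(G)$ be the set of pairs of distinct vertices with no common neighbour in $X$. Suppose $X$ consists of $k$ independent uniform samples. A pair with $c$ common neighbours in $V$ lies in $\Delta_X(G)$ with probability $(1-c/n)^k$, and $c(1-c/n)^k\le n/k$.

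We can therefore fix sets $X_1,X_2$ with $|X_i|\le k_i$ such that, writing $\Delta_i=\Delta_{X_i}(G)$,

$$\mathbb E_{G\sim\mu}\sum_{uv\in\Delta_i}\ \sum_{w\ne u,v}G_{wu}G_{wv}\le n^3/k_i.\tag{5}$$

Write $X\times A$ for the set of input coordinates $\{s,u\}$ with $s\in X$, $u\in A$ and $s\ne u$. The values on $X_i\times A$ determine $\Delta_i[A]$, the restriction of $\Delta_i$ to $A$.

Let $P_0$ consist of the $G\in P$ for which $u_G,v_G$ have a common neighbour in $X_1\cup X_2$. Apply Lemma 6 at rate $\rho_2$, with $I_0=\emptyset$, $I_s=(X_1\cup X_2)\times\{s\}$ and $P_S=\{G\in P_0:W_G\subseteq S\}$.

Given the data, we know which pairs in $S$ have a common neighbour in $X_1\cup X_2$. Every consistent graph in $P_S$ has an edge among these pairs, and no consistent triangle-free graph does. Testing these pairs costs $\lesssim|S|^2$, by Lemma 5(a),(c). Thus

$$C(P_0,\mu)\lesssim t^{474}+t^{467}+n^2\lesssim t^{474}.$$

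Every $G\in P\setminus P_0$ has $u_Gv_G\in\Delta_1\cap\Delta_2$.

### 5.2 The classification

For a fixed vertex $w$, use the setting of Section 3 on $V\setminus\{w\}$, with $x_u=G_{wu}$ and $z_{uv}=G_{uv}$. A witness is then a triangle through $w$. Write $C_w$ and $M_w$ for the corresponding quantities.

We first record a consequence of (5). Let $S$ be $\rho$-random, and let $G\sim\mu$ be independent of $S$ and of any other random sets in use. With these sets fixed, let $\nu_w$ be the law of $G$ conditioned on some information that determines $\Delta_i[S]$. Each pair lies in $S$ with probability $\rho^2$, so the tower property and (5) give

$$\rho^{-2}\sum_w\mathbb E\,M_w\big(\Delta_i[S\setminus\{w\}],\nu_w\big)\le n^3/k_i.\tag{6}$$

Now consider any $A\subseteq V$, any $w\in V$, and any value $\xi$ of the data on $X_1\times A$ with $\mu(\xi)>0$. Fix a tree $\mathcal T_{A,\xi,w}$ given by Lemma 9 for the distribution $\mu|\xi$, the vertex set $A\setminus\{w\}$, and the parameters $\theta,r$. Its expected cost under $\mu|\xi$ is

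$$\lesssim r^2/\theta=t^{162}.\tag{7}$$

Any graph $G$ with data $\xi$, positive or negative, reaches a leaf of this tree. Let $\nu(A,w,G)$ be $\mu$ conditioned on $\xi$ and on that leaf.

Let $G\in P\setminus P_0$ and $A\supseteq W_G$. Call the pair $(G,A)$ *heavy* if the data of $G$ on $X_1\times A$ have positive probability, and both $u_G$ and $v_G$ are heavy under $\nu(A,w_G,G)$. Otherwise call $(G,A)$ *light*.

Let $P_1$ consist of the $G\in P\setminus P_0$ for which $(G,A\cup W_G)$ is light with probability at least $1/2$, where $A$ is $\rho_1$-random. Let $P_2=P\setminus(P_0\cup P_1)$.

### 5.3 The light case

Apply Lemma 6 to $P_1$ at rate $\rho_1$, with $I_0=\emptyset$, $I_s=X_1\times\{s\}$ and

$$P_A=\{G\in P_1: W_G\subseteq A,\ (G,A)\text{ is light}\}.$$

The hypothesis of the lemma holds by the definition of $P_1$. The setup and update terms are $O(t^{474})$.

For the check, fix $A$ and data $\xi$ of positive probability. Split the positive inputs according to $w=w_G$, and run $\mathcal T_{A,\xi,w}$. Consider a leaf with distribution $\nu$. Each remaining positive input has a witness in $\Delta_1[A\setminus\{w\}]$ with a light endpoint. By Lemma 8, the cost at this leaf is

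$$\lesssim|A|+\theta^{1/3}|A|^{4/3}+M_w(\Delta_1[A\setminus\{w\}],\nu).$$

The first two terms have expectation $O(t^{186})$. By (6) and (7), the check term is

$$\lesssim\frac n{\rho_1^2}\,(t^{162}+t^{186})+\frac{n^3}{k_1}=O(t^{474}).$$

Hence $C(P_1,\mu)\lesssim t^{474}$.

### 5.4 The heavy case

Define $\rho_0$ by $(1-\rho_0)(1-\rho_2)=1-\rho_1$. Let the seed be a $\rho_0$-random set $B$, and let $S$ be an independent $\rho_2$-random set. Then $A=B\cup S$ is $\rho_1$-random. Given $A$, the set $S$ is a $t^{-12}$-random subset of $A$, since $\rho_2/\rho_1=t^{-12}$.

Apply Lemma 6 to $P_2$ at rate $\rho_2$, with

$$I_0=X_1\times B,\qquad I_s=(X_1\cup X_2)\times\{s\},$$

$$P_{B,S}=\{G\in P_2:W_G\subseteq S,\ (G,B\cup S)\text{ is heavy}\}.$$

The classification depends on $B$ and $S$ only through their union, so the hypothesis holds by the definition of $P_2$. The setup term is $O((a_1k_1+a_2k_2)^2)=O(t^{474})$, and the update term is $O(t^{467})$.

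The stored data consist of $\xi$ on $X_1\times A$ and $\xi'$ on $X_2\times S$. For the check, split the positive inputs according to $w=w_G$ and run the tree $\mathcal T_{A,\xi,w}$ of Section 5.2. This tree does not depend on $\xi'$. At a leaf there are two relevant distributions:

$$\nu=\mu\mid(\xi,\text{leaf}),\qquad \nu'=\mu\mid(\xi,\xi',\text{leaf}).$$

Let $U$ be the set of vertices of $S\setminus\{w\}$ that are heavy under $\nu$. Split $\Delta_1[U]$ into its repulsive edges $F$ and residual edges $R$, both with respect to $\nu$. None of $U,F,R$ depends on $\xi'$. Put $R'=R\cap\Delta_2[S]$, which is determined once $\xi'$ is also known.

Every remaining positive input has a witness in $F\cup R'$. By Lemma 5(a),(c), the check term is

$$\lesssim\rho_2^{-2}\sum_w\mathbb E_{B,S,\,G\sim\mu}\Big[\ell_{\mathcal T_{A,\xi,w}}(G)+C_w(F,\nu')+C_w(R',\nu')\Big].\tag{8}$$

We bound the three contributions in turn.

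**The tree.** Averaging over $\xi'$ recovers the distribution $\mu|\xi$. By (7), the contribution is $\lesssim(n/\rho_2^2)\,t^{162}=t^{474}$.

**The repulsive edges.** For fixed $B,S,w,\xi$ and leaf, $\nu$ is the mixture of the distributions $\nu'$, and $F$ is fixed. By Lemma 5(b), we may replace $C_w(F,\nu')$ by $C_w(F,\nu)$ in (8).

Condition on $A$ and $G$. This fixes $\nu$, while $S$ remains a $t^{-12}$-random subset of $A$. Suppose $|A|\le2a_1$. For each $\nu$-heavy $u\in A\setminus\{w\}$, the quantity $\sum_{v\in U}\psi(\Gamma_{uv})$ is a sum of independent random variables in $[0,t^6]$, because $|\Gamma_{uv}|\le1/\theta$. By (2), its mean is at most

$$t^{-12}\cdot2a_1/r=2t^{51}.$$

Chernoff bounds and a union bound show that, except with probability $\exp(-n^{\Omega(1)})$, we have $|A|\le2a_1$, $|S|\le2a_2$, and all these sums are at most $12t^{51}$. In that case Lemma 10 gives

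$$C_w(F,\nu)\lesssim t^{129}\sqrt{t^{51}\cdot t^{6}}+M_w(F,\nu)\le t^{158}+M_w(\Delta_1[S\setminus\{w\}],\nu).$$

The exceptional event contributes negligibly, since Lemma 7 always gives $C_w(F,\nu)\lesssim n^2$. By (6), the contribution to (8) is $\lesssim t^{312+158}+n^3/k_1=O(t^{474})$.

**The residual edges.** Applying (1) under $\nu$ gives

$$\theta^2|R'|\le\theta^2|R|\le2M_w(\Delta_1[S\setminus\{w\}],\nu).$$

Now apply Proposition 11 to $R'$ under $\nu'$, with threshold $\theta^2$ and $N=\max\{|S|,a_2\}$. Using the first entry of the minimum, we obtain

$$C_w(R',\nu')\lesssim N^{6/5}\theta^{-6/5}+\theta^{-2}M_w(\Delta_2[S\setminus\{w\}],\nu')+M_w(\Delta_1[S\setminus\{w\}],\nu).$$

The first term has expectation $O\big((t^{129}\cdot t^{6})^{6/5}\big)=O(t^{162})$. By (6), the contribution to (8) is

$$\lesssim\frac n{\rho_2^2}\,t^{162}+\frac{n^3}{\theta^2k_2}+\frac{n^3}{k_1}=O(t^{474}).$$

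Hence $C(P_2,\mu)\lesssim t^{474}$.

### 5.5 Completing the proof

By Lemma 5(a), for every distribution $\mu$ on triangle-free graphs,

$$C(P,\mu)\le C(P_0,\mu)+C(P_1,\mu)+C(P_2,\mu)\lesssim t^{474}.$$

Lemma 5(d) gives query complexity $\tilde O(t^{237})=\tilde O(n^{237/190})$. This proves Theorem 1. ∎

## References

1. L. Grover. A fast quantum mechanical algorithm for database search. STOC 1996.
2. F. Magniez, M. Santha, M. Szegedy. Quantum algorithms for the triangle problem. *SIAM J. Comput.*, 2007.
3. A. Belovs. Span programs for functions with constant-sized 1-certificates. STOC 2012.
4. T. Lee, F. Magniez, M. Santha. Improved quantum query algorithms for triangle finding and associativity testing. SODA 2013.
5. F. Le Gall. Improved quantum algorithm for triangle finding via combinatorial arguments. FOCS 2014.
6. T. Carette, M. Laurière, F. Magniez. Extended learning graphs for triangle finding. *Algorithmica*, 2020. arXiv:1609.07786.
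7. A Quantum Lower Bound for Triangle Finding. arXiv:2611.06751, 2026.
8. D. Gavinsky, T. Ito. A quantum query algorithm for the graph collision problem. arXiv:1204.1527, 2012.
9. A. Belovs. Learning-graph-based quantum algorithm for $k$-distinctness. FOCS 2012.
10. Breaking the quantum barriers for Graph Collision. arXiv:2611.05356, 2026.
11. S. Caroppo, G. Da Lozzo, G. Di Battista. Quantum Graph Drawing. arXiv:2307.08371, 2023.
12. A. Ambainis. Quantum walk algorithm for element distinctness. *SIAM J. Comput.*, 2007.
13. C. Y.-Y. Lin, H.-H. Lin. Upper bounds on quantum query complexity inspired by the Elitzur–Vaidman bomb tester. *Theory of Computing*, 2016.
14. S. Beigi, L. Taghavi. Quantum speedup based on classical decision trees. *Quantum*, 2020.
15. A. Montanari. Estimating random variables from random sparse observations. *European Trans. Telecommunications*, 2008.
16. P. Raghavendra, N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. SODA 2012.
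17. D. Kleitman, K. Winston. On the number of graphs without 4-cycles. *Discrete Math.*, 1982.
18. B. Barak, P. Raghavendra, D. Steurer. Rounding semidefinite programming hierarchies via global correlation. FOCS 2011.
19. B. Reichardt. Reflections for quantum query algorithms. SODA 2011.
20. T. Lee, R. Mittal, B. Reichardt, R. Špalek, M. Szegedy. Quantum query complexity of state conversion. FOCS 2011.
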